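\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\Lin}{\mathcal L}
\newcommand{\Res}{\mathcal R}
\newcommand{\V}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\pd}{\partial}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}
\newtheorem{kor}{Corollary}
\newtheorem{theorem}{Theorem}

\begin{document}

\title[The KP-I equation in three dimensions]{Space-time estimates for the
three-dimensional KP-I equation with applications to well-posedness in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{35Q53}

\begin{abstract}
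A trilinear estimate in the Bourgain spaces of the Kadomtsev-Petviashvili-I
equation on $\R^3$ is proved. It is combined with local smoothing to control
high frequency waves which travel through a rough background of arbitrary size.
It follows that the three-dimensional KP-I equation is locally well-posed for
data with $(1+|\xi|+|\eta|/|\xi|)^s\widehat{u_0}\in L^2$, $\frac12<s\le1$. Here
$s=1$ gives the energy space, and $s=\frac12$ is the scaling critical value.
Finite energy solutions are global below a mass-energy threshold.
\end{abstract}

\maketitle

\section{Introduction and main results}

In \cite{HSS} Herr, Sanwal and Schippa studied the Cauchy problem for the
three-dimensional Kadomtsev-Petviashvili-I (KP-I) equation
\begin{equation}\label{KP}
\left\{
\begin{array}{l}
\pd_tu+\pd_x^3u-\pd_x^{-1}\Delta_yu+\pd_x(u^2)=0,\qquad (x,y)\in\R\times\R^2,\\
u(x,y,0)=u_0(x,y),
\end{array}
\right.
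\end{equation}
which describes the transonic limit of the Gross-Pitaevskii equation \cite{CR}.
Real solutions formally conserve the $L^2$-norm and the energy
$$E(u)=\frac12\D(u)^2-\frac13\int u^3,\qquad
\D(u)^2=\|\pd_xu\|_{L^2}^2+\|\pd_x^{-1}\nabla_yu\|_{L^2}^2 .$$
In two dimensions, well-posedness in the energy space is a theorem of Ionescu,
Kenig and Tataru \cite{IKT}. In three dimensions the question has remained open.
The best result known to us is \cite[Theorem 1.1]{HSS}, which gives local
well-posedness if
$$\lb\xi\rb^{s}(1+|\eta|/|\xi|)\,\widehat{u_0}\in L^2\quad\text{for some } s>2 .$$
This requires more than two $x$-derivatives of $\pd_x^{-1}\nabla_yu_0$, so the
conservation laws are out of reach. Our aim is to solve \eqref{KP} in the energy
space, and in fact down to the scaling exponent.

We start from two observations used by Gr\"unrock \cite{G} for KP-II-type equations on
the three-dimensional torus. The first is the ``Schr\"odinger trick'', which goes
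back to Gr\"unrock, Panthee and Silva \cite{GPS}: once the $x$-frequency is frozen, the
linear equation is a Schr\"odinger equation in $y\in\R^2$, whose bilinear and
local smoothing estimates become available. The second is that a loss of
transverse derivatives can be paid for by the mixed part of the resonance
function, provided the loss is expressed through $\xi_1\eta_2-\xi_2\eta_1$. For
KP-I the two parts of the resonance function may cancel. Away from this
cancellation we follow the strategy of \cite{G}. Near it we reduce matters to
the planar equation. There remains one borderline interaction, which is handled by
the local smoothing effect of the frozen Schr\"odinger equation.

Some notation is needed for the statements. The variables dual to $(x,y,t)$ are
$(\zeta,\tau)=(\xi,\eta,\tau)$. We put $\lb\cdot\rb=(1+|\cdot|^2)^{\frac12}$ and
$$V=\frac{\eta}{\xi},\qquad m=1+|\xi|+|V|,\qquad
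\omega=\xi^3+\frac{|\eta|^2}{\xi},\qquad\sigma=\tau-\omega,\qquad \Lin=\pd_t-i\omega(D).$$
Equations $\Lin z=F$, among them \eqref{KP}, are understood in Duhamel's form.
For an even weight $w(\zeta)>0$ let
$$\|f\|_w=\|w\widehat f\|_{L^2_\zeta},\qquad
\|u\|_{X_{w,b}}=\|w\lb\sigma\rb^b\widehat u\|_{L^2_{\zeta\tau}},$$
cf. \cite{B}, and let $X^T_{w,b}$ be the space of restrictions to $0<t<T$ with the
quotient norm. For $w=m^s$ we write $X_{s,b}$, and we denote by $\E^s$ the space
of real functions with $\|f\|_{m^s}<\infty$. Thus $\E^1$ is the energy space.

Let $\Gamma$ be the set where $\zeta_1+\zeta_2+\zeta_3=0$ and
$\tau_1+\tau_2+\tau_3=0$, with the measure $d\zeta_1d\tau_1d\zeta_2d\tau_2$. An index
$i$ means evaluation at $(\zeta_i,\tau_i)$, and $\xi_*=\max_i|\xi_i|$. Since
$\sum\xi_i=0$ and $\sum\xi_iV_i=0$ on $\Gamma$, we have
\begin{equation}\label{q}
q:=\frac{\xi_2\eta_1-\xi_1\eta_2}{\xi_1\xi_2\xi_3}
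=\frac{V_1-V_2}{\xi_3}=\frac{V_2-V_3}{\xi_1}=\frac{V_3-V_1}{\xi_2},
\end{equation}
and the resonance relation takes the form
\begin{equation}\label{rr}
-(\sigma_1+\sigma_2+\sigma_3)=\Omega:=\omega_1+\omega_2+\omega_3=\xi_1\xi_2\xi_3\,(3-|q|^2).
\end{equation}
We call $\Res=\{2\le|q|^2\le4\}\subset\Gamma$ the resonant set.

\begin{theorem}\label{tri}
Let $0<\e\le1$ and $\beta=\frac12-\frac{\e}{20}$. Then
\begin{equation}\label{triest}
\int_\Gamma\frac{\xi_*\lb q\rb^{\frac14}}{\lb\xi_*\rb^{\e}}
\Big(\frac1{m_1^{1/2}}+\one_{\Res^c}\frac{\lb\xi_*\rb^{\frac12}}{m_1}\Big)
\prod_{i=1}^3|\widehat{u_i}(\zeta_i,\tau_i)|\ls\prod_{i=1}^3\|u_i\|_{X_{0,\beta}} .
\end{equation}
\end{theorem}

If $u_1$ carries a weight $m^r$ with $r>\frac12$, this recovers more than the
derivative in the nonlinearity, except when the interaction is resonant and $m_1$ is very
small compared with $\xi_*$. In that case an $\e$ is missing, and we regard
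$u_1$ as a coefficient of the linear equation. From now on the parameters are
related by
\begin{equation}\label{par}
\begin{gathered}
\tfrac12<r<1,\qquad\kappa=\tfrac12(r-\tfrac12),\qquad0<\delta\le\tfrac\kappa2,\qquad
\e=\tfrac{\delta\kappa}{40},\\
\gamma=\tfrac{\e}{20},\qquad\beta=\tfrac12-\gamma,\qquad\tfrac12<b\le1-\beta,\qquad c=10^{-4}.
\end{gathered}
\end{equation}
Constants may depend on them. For a unit vector $e\in\R^2$ we define the sectors
$$S_N^e(C)=\{\zeta:\ C^{-1}N\le|\xi|\le CN,\quad e\cdot V\ge C^{-1}N,\quad|V|\le CN\}.$$
By the spectrum of a function we mean the support of its spatial Fourier transform.

\begin{theorem}\label{lin}
For every $A\ge1$ there is an $N_0$ such that the following holds for $N\ge N_0$
and $0<T\le1$. Let $a$ be real, with spectrum in $\{m\le cN\}$ and
$\|a\|_{X_{r,b}}\le A$. If $z\in X^T_{0,b}$ has spectrum in $S^e_N(8)$ and
$\Lin z+a\pd_xz=R$ on $(0,T)$, then
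$$\|z\|_{X^T_{0,b}}\le N^{\delta}\big(\|z(0)\|_{L^2}+\|R\|_{X^T_{0,-\beta}}\big).$$
\end{theorem}

The loss $N^\delta$ is arbitrarily small however large $A$ is, whereas all the
other interactions gain a fixed power of $N$. This leads to our main result.

\begin{theorem}\label{local}
The Cauchy problem \eqref{KP} is locally well-posed in $\E^s$ for
$\frac12<s\le1$. In particular it is locally well-posed in the energy space.
\end{theorem}

Let $C_*$ be the best constant in the anisotropic Sobolev inequality
\begin{equation}\label{GN}
\Big|\int f^3\Big|\le C_*\|f\|_{L^2}^{\frac12}\D(f)^{\frac52},
\end{equation}
and let $\Theta=(\frac{6}{5C_*})^2$.

\begin{theorem}\label{global}
Let $u_0\in\E^1$ satisfy $\|u_0\|_{L^2}\D(u_0)<\Theta$ and
$\|u_0\|^2_{L^2}E(u_0)<\frac1{10}\Theta^2$, as all sufficiently small data do.
Then the solution of \eqref{KP} is global and bounded in $\E^1$. If in addition
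$u_0\in H^k$ for some $k\in\N$, then $u\in L^\infty_{loc}(\R,H^k)$.
\end{theorem}

Theorems \ref{tri} and \ref{lin} are proved in sections 2 and 3. Section 4
contains the applications and a precise version of Theorem \ref{local}. First we
add some remarks on the results and on related work.

1. On $\R^2$ the KP-I equation cannot be solved by iteration in the usual spaces
\cite{MST}. The method of frequency dependent time scales was introduced in \cite{IKT}
for that reason, and it also underlies \cite{HSS} and the planar results in \cite{KSS}.
We do not use such time scales. For KP-II on $\R^3$, where $\Omega$ has no
cancellation, Koch and Li \cite{KL} have treated small data in a critical space.
Solitary waves of \eqref{KP} in the energy space were constructed in \cite{dBS}.

2. The scaling $u\mapsto\lambda^2u(\lambda x,\lambda^2y,\lambda^3t)$ multiplies
$\|(|\xi|+|V|)^s\widehat{u_0}\|_{L^2}$ by $\lambda^{s-\frac12}$. So the lower bound in
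Theorem \ref{local} is the one suggested by scaling. We make no claim for
$s\le\frac12$, nor about smoothness of the flow map.

3. In the planar estimate, Lemma \ref{planar} below, a wave with small
$x$-frequency $M$ costs a factor $M^{-\frac12}$. If this wave has $|V|\le K$, the
third dimension contributes a factor $(MK)^{\frac12}$. The powers of $M$ cancel and
$K^{\frac12}$ is controlled by the weight $m^s$. In this respect the
three-dimensional problem is better behaved than the planar one.

4. Apart from \cite{G}, \cite{GPS} and Lemma \ref{planar}, which is taken from
\cite{IKT} (see also \cite{CIKS}), we use the following known ideas. Radon
transforms occur in bilinear Schr\"odinger estimates in \cite{PV}, and reductions of
trilinear estimates to a lower dimension occur in \cite{BH}, \cite{HK}. The local
smoothing arguments are those of \cite{K}, \cite{KPV}; for KP equations see
\cite{S}. Energy estimates are combined with Bourgain norms of lower regularity in
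\cite{MV}. Slowly growing weights are used to prove continuity of a flow in
\cite{KT}. The passage from Theorem \ref{local} to Theorem \ref{global} is the usual
trapping argument, cf. \cite{HR}.

\section{Proof of Theorem \ref{tri}}

Let $N_i\in2^{\Z}$ and $L_i\in2^{\N_0}$, and let $L_{min}\le L_{med}\le L_{max}$ be
the $L_i$ in increasing order. We rely on the following planar estimate
\cite[Lemma 5.1(a)]{IKT}.

\begin{lemma}\label{planar}
Let $g_1,g_2,g_3\in L^2(\R^3)$ be nonnegative, with $g_i$ supported in
$\{(\xi,\mu,\tau):N_i\le|\xi|\le2N_i,\ |\tau-\xi^3-\mu^2/\xi|\le2L_i\}$. If
\begin{equation}\label{small}
L_{max}\le2^{-21}N_1N_2N_3,
\end{equation}
then
$\int(g_1*g_2)g_3\ls(N_1N_2N_3)^{-\frac12}(L_1L_2L_3)^{\frac12}\prod_i\|g_i\|_{L^2}$.
\end{lemma}

Now let $f_i\ge0$ be functions on $\R^4$ supported in
$\{N_i\le|\xi|<2N_i,\ |\sigma|\le2L_i\}$. For $Q\in2^{\N_0}$ let $I$ be the integral
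of $f_1f_2f_3$ over the part of $\Gamma$ where
$$|\xi_1|\le|\xi_2|\le|\xi_3|\qquad\text{and}\qquad Q\le\lb q\rb<2Q .$$
We write $M=N_1$ and $N=N_3$. Then $I=0$ unless $N_2\in\{\frac N2,N\}$.

\begin{lemma}\label{dyadic}
Let $M\le K\le N$. Suppose that $K=N$, or that $f_1$ is supported in $\{|V|\le K\}$. Then
\begin{equation}\label{bil}
I\ls M^{\frac12}N^{-\frac12}K(L_{min}L_{med})^{\frac12}\prod_i\|f_i\|_{L^2}.
\end{equation}
If \eqref{small} holds, then also
\begin{equation}\label{LW}
I\ls N^{-1}K^{\frac12}(L_1L_2L_3)^{\frac12}\prod_i\|f_i\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
We begin with \eqref{bil}. Let $\{i,j,k\}=\{1,2,3\}$ with $L_k=L_{max}$ and $i<j$.
Fix $(\zeta_k,\tau_k)$ and put $L=\max(L_i,L_j)$. For given $\zeta_i$ the variable
$\tau_i$ ranges over a set of measure $O(\min(L_i,L_j))$, and by \eqref{rr} only
those $\zeta_i$ contribute for which $|\Omega+\sigma_k|\le4L$. By the Cauchy-Schwarz
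inequality it suffices to show that the set $U$ of contributing $\zeta_i$ satisfies
\begin{equation}\label{U}
|U|\ls LMK^2N^{-1}.
\end{equation}
We use the coordinates $\xi_i$ and $p=\eta_i-\xi_iV_k$, with Jacobian one. With
$h=\xi_i\xi_j$ we have $|p|=|hq|$ by \eqref{q}, so that
\begin{equation}\label{Op}
\Omega=\xi_k\Big(3h-\frac{|p|^2}{h}\Big),\qquad
\frac{\pd\Omega}{\pd\xi_i}\Big|_{p}=\xi_k(\xi_j-\xi_i)(3+|q|^2).
\end{equation}
In particular, for fixed $p$ the $\xi_i$-axis splits into four intervals on which
$\Omega$ is monotone.

{\bf Case a:} $k\neq1$, so $i=1$, and $K>\frac N{100}$. We freeze $\xi_1$, as in \cite{G}. Then
$p$ lies in an annulus or disc of area $O(L|h/\xi_k|)=O(LM)$. Hence $|U|\ls LM^2$, which
gives \eqref{U}.

{\bf Case b:} $k\ne1$ and $K\le\frac N{100}$. Here $|\eta_1|\le2MK$, and $|V_k|\ls NQ$ by
\eqref{q}. So $p$ lies within distance $2MK$ of a segment of length $O(MNQ)$, that
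is, in a set of area $O(M^2KNQ)$. Since $M\le K$, \eqref{Op} gives
$|\pd\Omega/\pd\xi_1|\gs N^2Q^2$ on $U$. Hence $|U|\ls LM^2KN^{-1}$, and \eqref{U} follows.

{\bf Case c:} $k=1$, so $i=2$. Here we localize before applying the Cauchy-Schwarz
inequality. We may assume that $f_1$ is supported in $\{|V-V_0|\le KQ\}$ for some
$V_0$. For $K<N$ this is part of the hypothesis. For $K=N$ we cut the $V$-plane into
squares of side $NQ$; since $|V_1-V_2|\ls NQ$, the corresponding pieces of $f_2$
have bounded overlap. Now $\zeta_1$ lies in the parallelepiped
$$\{|\xi|\le2M,\ |\eta-\xi V_0|_\infty\le2MKQ\}.$$
We tile $\R^3$ by its translates. If $\zeta_2$ lies in one tile, then $\zeta_3$ lies in
one of $O(1)$ tiles, and conversely. So we may assume that $\zeta_2$ is confined to
one tile. For fixed $\zeta_1$ the vector $p=\eta_2-\xi_2V_1$ then varies in a disc of
radius $O(MKQ)$. As $\xi_2$ and $\xi_3$ have opposite signs,
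$|\pd\Omega/\pd\xi_2|\gs MNQ^2$ on $U$. Thus $|U|\ls L(MKQ)^2(MNQ^2)^{-1}$, which is \eqref{U}.

We turn to \eqref{LW}. By \eqref{rr} and \eqref{small} only points of $\Res$
contribute, so that $\frac N2\le|V_1-V_j|\le4N$ for $j=2,3$. We cut the $V$-plane into
squares of side $\frac K{10}$. We may assume that $V_1$ lies in one such square $Y$
and that $f_2,f_3$ are supported where $\frac N4\le\dist(V,Y)\le4N$. Indeed, either
$O(1)$ squares matter, or $K=N$ and the latter sets have bounded overlap.

By \eqref{q} the points $V_1,V_2,V_3$ lie on a line. We write lines as
$\ell=\{\varrho e^\perp+\lambda e:\lambda\in\R\}$ with $e=(\cos\vartheta,\sin\vartheta)$,
$0\le\vartheta<\pi$, $\varrho\in\R$, and put $d\ell=d\varrho\,d\vartheta$. The substitution
$V_i=\varrho e^\perp+\lambda_ie$ gives
\begin{equation}\label{BP}
dV_1dV_2=|\lambda_1-\lambda_2|\,d\lambda_1d\lambda_2\,d\ell .
\end{equation}
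With $\mu_i=\xi_i\lambda_i$ and $|\lambda_1-\lambda_2|=|\xi_3q|$ this becomes
$d\eta_1d\eta_2=|\xi_1\xi_2\xi_3||q|\,d\mu_1d\mu_2\,d\ell$. Define
$$g_i^\ell(\xi,\mu,\tau)=f_i(\xi,\ \mu e+\xi\varrho e^\perp,\ \tau+\varrho^2\xi).$$
The change of variables in this formula is linear, and it turns $\sigma$ into
$\tau-\xi^3-\mu^2/\xi$. So Lemma \ref{planar} applies to $g_1^\ell$, $g_2^\ell$ and
$g_3^\ell(-\,\cdot)$ for every $\ell$. Let
$$F_i(V)=\int f_i(\xi,\xi V,\tau)^2\xi^2\,d\xi d\tau,\qquad G_i(\ell)=\int_\ell F_i .$$
Then $\|F_i\|_{L^1}=\|f_i\|^2_{L^2}$ and $\|g_i^\ell\|^2_{L^2}\sim N_i^{-1}G_i(\ell)$.
All powers of the $N_i$ cancel, and we obtain
$$(L_1L_2L_3)^{-\frac12}I\ls\int(G_1G_2G_3)^{\frac12}d\ell
\le\Big(\int G_1G_2\,d\ell\Big)^{\frac12}\Big(\int_{\ell\cap Y\neq\emptyset}G_3\,d\ell\Big)^{\frac12}.$$
By \eqref{BP},
$$\int G_1G_2\,d\ell=\iint\frac{F_1(V_1)F_2(V_2)}{|V_1-V_2|}dV_1dV_2\ls N^{-1}\|F_1\|_{L^1}\|F_2\|_{L^1}.$$
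From each point in the support of $F_3$ the square $Y$ is seen under an angle
$O(K/N)$. So the integral of $G_3$ is $O(KN^{-1}\|F_3\|_{L^1})$, and \eqref{LW} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tri}]
Put $\gamma=\frac\e{20}$. We prove \eqref{triest} with $m_1$ replaced by
$m_{min}=\min_im_i$. This version is symmetric, so we may assume
$|\xi_1|\le|\xi_2|\le|\xi_3|$. We decompose dyadically with respect to $|\xi_i|$,
$\lb\sigma_i\rb$ and $\lb q\rb$. For given $N$ we further split the first factor into
the pieces $\frac K2<m_1\le K$, where $1\le K<N$ is dyadic, and a remainder, for which we
set $K=N$. There are $O(\log(2+N))$ values of $K$. Lemma \ref{dyadic} applies to each
of them, and $K\ls m_{min}$ in all cases.

If \eqref{small} holds, we are in $\Res$, so $Q\sim1$, and we use \eqref{LW} together
with $L_1L_2L_3\ls(MN^2)^3$. If \eqref{small} fails, then $L_{max}\gs MN^2Q^2$; for large
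$Q$ this follows from \eqref{rr}. Then we use \eqref{bil} and
$$(L_{min}L_{med})^{\frac12}\le L_{max}^{-\frac12+6\gamma}(L_1L_2L_3)^{\frac12-2\gamma}.$$
In both cases
$$I\ls J\,Q^{-1}(MN^2Q^2)^{6\gamma}(L_1L_2L_3)^{-\gamma}\prod_i\|u_i\|_{X_{0,\beta}},$$
with $J=N^{-1}K^{\frac12}$ in the first case and $J=N^{-\frac32}K\le N^{-1}K^{\frac12}$ in the
second. Hence $NJm_{min}^{-1/2}\ls1$ always. In the second case, which covers $\Res^c$,
also $NJ\lb N\rb^{\frac12}m_{min}^{-1}\ls1$; for $N\le1$ recall that $K=N$. We are left with
$$\sum\Big(\frac MN\Big)^{6\gamma}\frac{N^{18\gamma}\log(2+N)}{\lb N\rb^{\e}}\,
Q^{-\frac34+12\gamma}(L_1L_2L_3)^{-\gamma},$$
summed over dyadic $M\le N$ and $Q,L_i\ge1$. This is finite.
\end{proof}

We return to the parameters \eqref{par}. The interactions with a gain are those
whose symbols are dominated by
$$H=\xi_*\lb q\rb^{\frac14}\Big(\one_{\Res^c}+\min\Big(1,\frac{m_1}{\lb\xi_*\rb}\Big)\Big).$$

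\begin{kor}\label{gain}
We have
$$\int_\Gamma H\lb\xi_*\rb^{\kappa}\prod_{i=1}^3|\widehat{u_i}(\zeta_i,\tau_i)|
\ls\|u_1\|_{X_{r,\beta}}\|u_2\|_{X_{0,\beta}}\|u_3\|_{X_{0,\beta}}.$$
\end{kor}

\begin{proof}
With $\lambda=\lb\xi_*\rb/m_1$ we have
$\lb\xi_*\rb^{\kappa}m_1^{-r}=\lb\xi_*\rb^{-\kappa}m_1^{-1/2}\lambda^{2\kappa}$. Now use
$\min(1,\lambda^{-1})\lambda^{2\kappa}\le1$, $\lambda^{2\kappa}\le1+\lambda^{\frac12}$, $\e\le\kappa$
and \eqref{triest}.
\end{proof}

\section{Proof of Theorem \ref{lin}}

We recall some standard facts, cf. \cite{GTV}. Characteristic functions of intervals
are uniformly bounded multipliers on $H^{\beta'}(\R)$ for $|\beta'|<\frac12$. For $T\le1$,
\begin{align}
\|z\|_{X^T_{w,b}}&\sim\|z(0)\|_w+\|\one_{[0,T]}\Lin z\|_{X_{w,b-1}}
\ls\|z(0)\|_w+\|\Lin z\|_{X^T_{w,-\beta}},\label{duh}\\
\|\one_{[0,T]}z\|_{X_{w,\beta}}&\ls T^{\frac\gamma2}\|z\|_{X^T_{w,b}}.\label{time}
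\end{align}
By \eqref{duh}, \eqref{time} and density, the identity
$\frac d{dt}(z,\tilde z)=(\Lin z,\tilde z)+(z,\Lin\tilde z)$ for the scalar product of
$L^2(\R^3)$ holds in integrated form whenever $z(0),\tilde z(0)\in L^2$ and
$\Lin z,\Lin\tilde z\in X^T_{0,-\beta}$.

After a rotation we may assume $e=(1,0)$. We write $y=(y',y'')$,
$\eta=(\eta',\eta'')$ and $S(C)=S^e_N(C)$, and $N$ is large throughout. From
$V(\zeta+\zeta_1)-V(\zeta)=\frac{\xi_1}{\xi+\xi_1}(V_1-V(\zeta))$ we see that
\begin{equation}\label{sect}
S(8)+\{m\le cN\}\subset S(9).
\end{equation}
Fix a real Schwartz function $\theta$ on $\R$ with $\widehat\theta$ supported in $[-1,1]$,
$\theta>0$ on $[0,1]$ and $\int\theta^2=1$. For $\lambda\in\R$ let
$$\theta_\lambda(y')=\theta(y'-\lambda),\qquad\varphi_\lambda=\one_{(\lambda,\infty)}*\theta^2 .$$
Multiplication by these functions takes spectra in $S(9)$ to spectra in $S(10)$.
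Let $\V$ be the Fourier multiplier with symbol $\eta'/\xi$, which is positive and of
size $N$ on $S(10)$. For frozen $\xi$ the operator $\omega(D)$ equals
$\xi^3-\xi^{-1}\Delta_y$. Since $\varphi_\lambda'=\theta_\lambda^2$, the commutator
identity of the Schr\"odinger theory reads
\begin{equation}\label{comm}
\Lin(\varphi_\lambda z)=\varphi_\lambda\Lin z-2\theta_\lambda\V(\theta_\lambda z).
\end{equation}

\begin{lemma}\label{free}
If $F$ has spectrum in $S(10)$, then
\begin{equation}\label{dual}
\|F\|_{X_{0,-\beta}}\ls N^{-\frac12+\e}\|F\|_{L^1_{y'}L^2_{xy''t}} .
\end{equation}
If $F$ has spectrum in $S(9)$, then, uniformly in $\lambda$,
\begin{equation}\label{mult}
\|\varphi_\lambda F\|_{X_{0,\pm\beta}}\ls\|F\|_{X_{0,\pm\beta}} .
\end{equation}
\end{lemma}

\begin{proof}
Freeze $(\xi,\eta'',\tau)$. On $S(10)$ the variable $\eta'$ ranges over an interval $J$
of length $O(N^2)$, on which $|\pd\sigma/\pd\eta'|\sim N$. Hence
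$\int_J\lb\sigma\rb^{-2\beta}d\eta'\ls N^{-1+6\gamma}$. We bound the supremum of
$|\widehat F|$ over $\eta'$ by the $L^1_{y'}$-norm of the partial Fourier transform.
Minkowski's inequality then gives \eqref{dual}.

Moreover $\lb\sigma\rb\sim\lb N(\eta'-\eta_0)\rb$ on $J$ for some $\eta_0\in\R$. By
modulation and scaling, characteristic functions of half-lines are bounded
multipliers for the norms $\|\lb N(\eta'-\eta_0)\rb^{\pm\beta}\widehat f\|_{L^2(\R)}$,
uniformly in $N$ and $\eta_0$. The function $\varphi_\lambda$ is an average of such
functions. Since both $F$ and $\varphi_\lambda F$ have spectrum in $S(10)$, \eqref{mult} follows.
\end{proof}

Next we cut space into slabs, on each of which the coefficient is small up to a term
concentrated near the boundary. A plain cutoff in $y'$ would destroy the
bound on $V$ for small $\xi$, so it is smoothed on a scale depending on $\xi$.

\begin{lemma}\label{slab}
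Let $\|a\|_{X_{r,b}}\le A$, $\rho\ge2$ and $n=\lceil\rho^{10}\rceil$. There are points
$-\infty=\lambda_0<\lambda_1<\dots<\lambda_n=\infty$ and functions $g_1,\dots,g_n$ with
spectrum in $\{m\le5\rho\}$ such that, with $I_j=(\lambda_{j-1},\lambda_j)$ and
$\chi_j=(\one_{I_j}*\theta^2)(y')$,
\begin{equation}\label{slabest}
\|a-g_j\|_{X_{\frac12,\beta}}\ls A\rho^{-2\kappa},\qquad
\sum_{k\in\Z}\|\chi_jg_j\|_{L^\infty(\{k\le y'\le k+1\})}\ls A\rho^5 .
\end{equation}
\end{lemma}

\begin{proof}
Let $a_\rho$ be the part of $a$ with $m\le\rho$, so that
$\|a-a_\rho\|_{X_{\frac12,\beta}}\le A\rho^{-2\kappa}$. Since $|\omega|\le m^3$ and
$b\le\frac23$, we have $\|a_\rho\|_{H^b_tL^2}\ls A\rho^2$. The set function
$I\mapsto\|\one_I(y')a_\rho\|^2_{H^b_tL^2}$ is an absolutely continuous measure on $\R$.
We choose intervals $I_j$ of equal measure and get
$\|\one_{I_j}a_\rho\|_{H^b_tL^2}\ls A\rho^{-3}$.

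Let $\psi\in C_c^\infty(-2,2)$ be even with $\psi=1$ on $[-1,1]$, and let $\Psi$ be the
multiplier with symbol $\psi(\eta'/(\rho\xi))$. Then $\Psi a_\rho=a_\rho$. We define
$$g_j=\Psi(\one_{I_j^c}a_\rho),\qquad\text{so that}\qquad a_\rho-g_j=\Psi(\one_{I_j}a_\rho).$$
On the spectra of these functions $|\xi|\le\rho$, $|\eta'|\le2\rho|\xi|$ and
$|\eta''|\le\rho|\xi|$, hence $m\le5\rho$. Therefore
$$\|a_\rho-g_j\|_{X_{\frac12,\beta}}\ls\rho^{\frac12+\frac32}\|\one_{I_j}a_\rho\|_{H^b_tL^2}\ls A\rho^{-1},$$
which proves the first estimate.

For the second one we freeze $\xi$ and put $h=\rho|\xi|$ and
$G(\xi)=\|\F_xa_\rho(\xi)\|_{H^b_tL^2_y}$. Then $\Psi$ is convolution in $y'$ with
$h\check\psi(h\,\cdot)$. The Cauchy-Schwarz inequality in $y'$, Bernstein's inequality in
$y''$ and Sobolev's embedding in $t$ give
$$|\F_xg_j(\xi,y,t)|\ls h^{\frac12}\lb h\dist(y',I_j^c)\rb^{-2}\cdot h^{\frac12}G(\xi).$$
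Also $0\le\chi_j\ls\lb\dist(y',I_j)\rb^{-2}$, and
$$\sum_k\sup_{k\le y'\le k+1}\lb h\dist(y',I_j^c)\rb^{-2}\lb\dist(y',I_j)\rb^{-2}\ls1+h^{-1}.$$
So the sum in \eqref{slabest} is bounded by a multiple of
$\int_{|\xi|\le\rho}(1+h)G(\xi)\,d\xi\ls\rho^{\frac52}\|G\|_{L^2}\ls A\rho^5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lin}]
We abbreviate
$$Z=\|z\|_{X^T_{0,b}},\qquad W=\|z(0)\|_{L^2}+\|R\|_{X^T_{0,-\beta}},\qquad
\Lambda^2=N\sup_\lambda\int_0^T\|\theta_\lambda z\|^2_{L^2}\,dt .$$
Since $a$ is real and $\varphi_\lambda$ does not depend on $x$, \eqref{comm} gives
$$\frac d{dt}(\varphi_\lambda z,z)+2(\V\theta_\lambda z,\theta_\lambda z)
=2\,\mathrm{Re}\,(R,\varphi_\lambda z)+((\pd_xa)z,\varphi_\lambda z).$$
We integrate over $(0,T)$ and use $0\le\varphi_\lambda\le1$. By \eqref{mult} and \eqref{time},
$\|\one_{[0,T]}\varphi_\lambda z\|_{X_{0,\beta}}\ls Z$. In the last term $\xi_*\sim N$ and the
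symbol satisfies $|\xi_1|\ls H$, so Corollary \ref{gain} applies. We obtain the local
smoothing estimate
\begin{equation}\label{kato}
\Lambda^2\ls W^2+WZ+AN^{-\kappa}Z^2 .
\end{equation}

Now apply Lemma \ref{slab} with $\rho=N^{\delta/40}$, so that $N^\e=\rho^\kappa$. We have
$\chi_j=\varphi_{\lambda_{j-1}}-\varphi_{\lambda_j}$ and $\sum_j\chi_j=1$, with the
conventions $\varphi_{-\infty}=1$ and $\varphi_\infty=\theta_{\pm\infty}=0$. The functions
$z_j=\chi_jz$ belong to $X^T_{0,b}$, because $\omega$ is bounded on $S(10)$. By \eqref{comm},
$$\Lin z_j=-(a-g_j)\pd_xz_j+\chi_jR+F_j,$$
where
$$F_j=-\chi_jg_j\pd_xz-2\theta_{\lambda_{j-1}}\V(\theta_{\lambda_{j-1}}z)
+2\theta_{\lambda_j}\V(\theta_{\lambda_j}z).$$
Theorem \ref{tri}, duality and \eqref{slabest} give
$$\|(a-g_j)\pd_xz_j\|_{X^T_{0,-\beta}}\ls N^\e A\rho^{-2\kappa}\|z_j\|_{X^T_{0,b}}
=A\rho^{-\kappa}\|z_j\|_{X^T_{0,b}} .$$
By \eqref{sect} the spectrum of $R$ lies in $S(9)$, so that
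$\|\chi_jR\|_{X^T_{0,-\beta}}\ls W$ by \eqref{mult}. Likewise the spectrum of $F_j$ lies in
$S(10)$. The $L^2$-norm of $\pd_xz$ on $\{0<t<T,\ k\le y'\le k+1\}$ is $O(N^{\frac12}\Lambda)$,
and so is that of $\V(\theta_\lambda z)$ on $\{0<t<T\}$. Hence \eqref{dual} and
\eqref{slabest} yield
$$\|F_j\|_{X^T_{0,-\beta}}\ls N^{-\frac12+\e}\|\one_{[0,T]}F_j\|_{L^1_{y'}L^2_{xy''t}}\ls A\rho^6\Lambda .$$
We insert these bounds into \eqref{duh}. For $N\ge N_0(A)$ the first one is absorbed, and
$\|z_j\|_{X^T_{0,b}}\ls W+A\rho^6\Lambda$. Summing over $j$ and increasing $N_0$ we get
$Z\le\rho^{17}(W+\Lambda)$. Together with \eqref{kato} this gives
$$Z\ls\rho^{17}\big(W+W^{\frac12}Z^{\frac12}\big)+A^{\frac12}\rho^{17}N^{-\frac\kappa2}Z .$$
Since $\rho^{17}\le N^{\frac\kappa4}$, the last term is absorbed for large $N$. Thus
$Z\ls\rho^{34}W$. As $\rho^{40}=N^\delta$, the claim follows after a last increase of $N_0$.
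\end{proof}

\section{Applications to the KP-I equation}

We estimate solutions and their differences at the same time. A weight is called
admissible if it has one of the forms
$$w=1,\qquad w=\lb\zeta\rb^k\quad(k\ge1),\qquad w=\Phi(m),$$
where $\Phi:[1,\infty)\to(0,\infty)$ is strictly increasing and $\lambda^{-\frac54}\Phi(\lambda)$
is nonincreasing. We put $w^\pm=w\lb\xi\rb^{\pm\delta}$. Let $B_w(v,z)$ be the bilinear
Fourier multiplier with symbol $\one_{\{w_1\le w_2\}}$, where $\zeta_1$ is the frequency of $v$ and
$\zeta_2$ that of $z$. For $w=1$ this is the product $vz$. The other admissible weights have
level sets of measure zero, so that for them
\begin{equation}\label{square}
u^2=B_w(2u,u).
\end{equation}
The critical part of $\Gamma$ is $\Res_0=\Res\cap\{m_1\le c\,\xi_*\}$.

\begin{lemma}\label{weights}
Let $w$ be admissible.
\begin{itemize}
\item[(i)] If $w_1\le w_2$ at a point of $\Gamma$, then
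$|\xi_3|w_3\ls\xi_*\lb q\rb^{\frac14}w_2$. Outside $\Res_0$ this is $\ls Hw_2$.
\item[(ii)] On $\Res_0$ we have $|\xi_j|\le|V_j|\le3|\xi_j|$ and $w_1\le w_j$ for $j=2,3$, and
$|\xi_2w_2^2+\xi_3w_3^2|\ls Hw_2w_3$.
\item[(iii)] For $N\ge1$ the weight is comparable to a constant $w_N$ on $S^e_N(9)$, and
its values there are not less than its values on $\{m\le cN\}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $w=1$ and $w=\lb\zeta\rb^k$ we have $w_3\ls w_2$. If $w=\Phi(m)$, then $m_1\le m_2$
and hence $\xi_*\le2m_2$. From $V_3=V_2-\xi_1q$ we get $m_3\ls\lb q\rb m_2$, and from
$\sum\xi_iV_i=0$ we get $|\xi_3|m_3\ls\xi_*m_2$. Thus
$$w_3\le\max\Big(1,\frac{m_3}{m_2}\Big)^{\frac54}w_2\ls\frac{\xi_*}{|\xi_3|}\lb q\rb^{\frac14}w_2 .$$
Outside $\Res_0$ we have $H\sim\xi_*\lb q\rb^{\frac14}$.

(ii) Here $(1-c)\xi_*\le|\xi_j|\le\xi_*$ and $\sqrt2\le|q|\le2$, so the bounds on $V_j$ follow
from \eqref{q}. In particular $m_j\sim\xi_*$ and $|\zeta_j|\ge\xi_j^2$, while
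$|\zeta_1|\le m_1^2\le cm_1\xi_*$. Moreover $|m_2-m_3|\le3|\xi_1|$ by \eqref{q}. For each type of
weight this gives $w_1\le w_j$, $w_2\sim w_3$ and $|w_2-w_3|\ls m_1\xi_*^{-1}w_2$. Since
$|\xi_2+\xi_3|\le m_1\ls H$, the last claim follows.

(iii) On $S^e_N(9)$ we have $\frac N9\le m\ls N$ and $\frac{N^2}{81}\le|\zeta|\ls N^2$, while
$|\zeta|\le c^2N^2$ on $\{m\le cN\}$.
\end{proof}

\begin{lemma}\label{apriori}
Let $w$ be admissible. There is a constant $C_w\ge1$, and for each $A\ge1$ a time
$T_0(A,w)\in(0,1]$, with the following property. Let $T\le T_0$, let $v$ and
$z\in X^T_{w^+,b}$ be real, $\|v\|_{X_{r,b}}\le A$, and
$$\Lin z+\pd_xB_w(v,z)=0\quad\text{on }(0,T).$$
Then
\begin{equation}\label{ap}
\|z\|_{X^T_{w^-,b}}+\sup_{0\le t\le T}\|z(t)\|_w\le C_w\|z(0)\|_w .
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=\|z\|_{X^T_{w^-,b}}$, and let $N_0=N_0(A)$ be as in Theorem \ref{lin}. Implicit
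constants do not depend on $A$. Choose a smooth dyadic partition of unity
$\sum_N\psi_0(\xi/N)=1$ with $\psi_0\ge0$ supported in $\frac12\le|\xi|\le2$. For the four
vectors $e=(\pm1,0),(0,\pm1)$ choose smooth functions $\psi_e$ supported in
$\{|V|\le4,\ e\cdot V\ge\frac12\}$ whose sum equals one on $\{1\le|V|\le3\}$. Let $P_{N,e}$
have the symbol
$$p_{N,e}(\zeta)=\psi_0(\xi/N)\,\psi_e(V/|\xi|).$$
This is a fixed test function of $(\xi/N,\eta/N^2)$, and it is supported in $S^e_N(8)$. We
put $\Pi=\sum_{N\ge N_0}\sum_eP_{N,e}$.

{\bf Step 1:} the estimate for $(1-\Pi)z$. By Lemma \ref{weights} (ii) the symbol of $1-\Pi$
vanishes at the output frequency $-\zeta_3$ on $\Res_0\cap\{\xi_*\ge4N_0\}$. On the rest of
$\Gamma$, Lemma \ref{weights} (i) gives $\one_{\{w_1\le w_2\}}|\xi_3|w_3\ls N_0Hw_2$. Since
$w_2\le\lb\xi_*\rb^\delta w_2^-$, Corollary \ref{gain}, \eqref{duh} and \eqref{time} yield
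$$\|(1-\Pi)z\|_{X^T_{w^-,b}}\ls\|z(0)\|_w+N_0AT^{\frac\gamma2}Z .$$

{\bf Step 2:} the estimate for $\Pi z$. Let $N\ge N_0$, $P=P_{N,e}$, $p=p_{N,e}$, and let $a$
be the part of $v$ with $m\le cN$, which is real. By \eqref{sect} and Lemma \ref{weights} (iii)
we have $PB_w(a,z)=P(az)$. Hence $\Lin Pz+a\pd_xPz=R$, where
$$R=-P\pd_xB_w(v-a,z)-\big(P\pd_x(az)-a\pd_xPz\big).$$
In the first term $m_1>cN$ and $|\xi_3|\sim N$. So $m_1\gs\xi_*\gs N$ and
$H\sim\xi_*\lb q\rb^{\frac14}$, and by Lemma \ref{weights} (i) the symbol is $O(Hw_2/w_N)$. In the
second term $\zeta_2\in S^e_N(9)$ and $\xi_*\sim N$, and the modulus of the symbol is
$$|(\xi_1+\xi_2)p(\zeta_1+\zeta_2)-\xi_2p(\zeta_2)|\ls|\xi_1|+\frac{|\eta_1|}N\ls m_1\ls H\frac{w_2}{w_N}.$$
Corollary \ref{gain} and \eqref{time} give
$w_N\|R\|_{X^T_{0,-\beta}}\ls N^{\delta-\kappa}AT^{\frac\gamma2}Z$. By Theorem \ref{lin},
$$\|Pz\|_{X^T_{w^-,b}}\sim w_NN^{-\delta}\|Pz\|_{X^T_{0,b}}
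\ls\|Pz(0)\|_w+N^{-\frac\kappa2}AT^{\frac\gamma2}Z .$$
The spectra of these pieces have bounded overlap, so we may sum the squares over $N$ and $e$.
Together with Step 1 we obtain $Z\ls\|z(0)\|_w+N_0AT^{\frac\gamma2}Z$. Thus
$Z\ls\|z(0)\|_w$ if $T_0$ is small.

{\bf Step 3:} the energy estimate. We have $\lb\xi_*\rb^\e\ls m_1^{2\kappa}\lb\xi_2\rb^\delta$. So
Theorem \ref{tri}, Lemma \ref{weights} (i) and the assumption $z\in X^T_{w^+,b}$ show that
$\Lin z\in X^T_{w,-\beta}$ and that the following integral converges absolutely. With
$z^t=\one_{[0,t]}z$,
$$\big|\|z(t)\|_w^2-\|z(0)\|_w^2\big|\ls\Big|\int_\Gamma\one_{\{w_1\le w_2\}}\,\xi_3w_3^2\,
\widehat v(\zeta_1,\tau_1)\widehat{z^t}(\zeta_2,\tau_2)\widehat{z^t}(\zeta_3,\tau_3)\Big| .$$
The set $\Res_0$ is symmetric in the indices $2$ and $3$, and $w_1\le w_2$ holds on it. There we
may therefore replace the symbol by $\frac12(\xi_2w_2^2+\xi_3w_3^2)$. By Lemma \ref{weights} the
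symbol is then everywhere bounded by a multiple of $Hw_2w_3\le H\lb\xi_*\rb^\kappa w_2^-w_3^-$.
Corollary \ref{gain} and \eqref{time} bound the integral by a multiple of $AT^\gamma Z^2$, and
\eqref{ap} follows.
\end{proof}

If we only assume $T\le1$, we can subdivide the time interval and still obtain
\begin{equation}\label{ap2}
\sup_{0\le t\le T}\|z(t)\|_w\le C(A,w)\|z(0)\|_w .
\end{equation}

By a solution of \eqref{KP} we mean a real function $u\in C([0,T],L^2)$ which satisfies
Duhamel's formula. This makes sense since $\pd_x(u^2)\in C([0,T],H^{-3})$. Negative times are
covered by the symmetry $(x,t)\mapsto(-x,-t)$.

\begin{theorem}[precise version of Theorem \ref{local}]\label{precise}
Let $\frac12<s\le1$ and $B\ge1$. There is a $T=T(s,B)>0$ such that for each $u_0\in\E^s$ with
$\|u_0\|_{\E^s}\le B$ the problem \eqref{KP} has a solution $u\in C([0,T],\E^s)$ with the
following properties.
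\begin{itemize}
\item[(i)] It belongs to $\bigcup_{r,b>\frac12}X^T_{r,b}$ and is the only solution in this class.
\item[(ii)] On this ball of data the map $u_0\mapsto u$ is continuous from $\E^s$ to
$C([0,T],\E^s)$, and Lipschitz continuous from $L^2$ to $C([0,T],L^2)$.
\item[(iii)] The $L^2$-norm is conserved. For $s=1$ the energy is conserved, too.
\item[(iv)] If $u_0\in H^k$ for some $k\in\N$, then $u\in L^\infty([0,T],H^k)$.
\end{itemize}
\end{theorem}

\begin{proof}
The difference $z=u-\tilde u$ of two solutions satisfies $\Lin z+\pd_x((u+\tilde u)z)=0$. If both
lie in the class in (i), they lie in a common space $X^T_{r,b}$ with parameters as in
\eqref{par}. Since $\lb\xi\rb^\delta\le m^r$, estimate \eqref{ap2} applies with $w=1$ and with a
real extension of $u+\tilde u$ as $v$. This proves uniqueness.

For the existence we fix $r\in(\frac12,s)$, $\delta=\min(\frac\kappa2,s-r)$ and $b=1-\beta$.
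Assume first that $\widehat{u_0}$ has compact support in $\{\xi\ne0\}$. The classical energy
method gives a maximal solution $u\in C([0,T^*),H^\infty)$, whose $H^3$-norm is unbounded if
$T^*<\infty$; cf. \cite{S}, \cite{IN}. (This method uses of the linear part only that it generates
a unitary group of Fourier multipliers.) We have $u^2\in C([0,T^*),H^k\cap L^1_xH^k_y)$ for all $k$, and
$|\xi|m^{\frac54}\ls\lb\zeta\rb^3(1+|\xi|^{-\frac14})$. As $|\xi|^{-\frac14}$ is locally square
integrable, $\pd_x(u^2)$ is continuous in time with respect to $\|\cdot\|_{w^+}$ for every
admissible $w$. So $u\in X^{T'}_{w^+,b}$ for $T'<T^*$, and the function
$$\nu(T')=\|u_0\|_{\E^r}+\|\one_{[0,T']}\pd_x(u^2)\|_{X_{r,b-1}}$$
is continuous, with $\nu(0)\le B$. By \eqref{duh} it agrees with $\|u\|_{X^{T'}_{r,b}}$ up to a
factor $C_1\ge1$, if $T'\le1$.

Let $C=C_{m^s}$, $A=5C_1^2CB$ and $T=T_0(A,m^s)$. Suppose that $T'\le T$, $T'<T^*$ and
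$\nu(T')\le2C_1CB$. Then $2u$ has a real extension from $(0,T')$ with $X_{r,b}$-norm at most $A$.
By \eqref{square}, Lemma \ref{apriori} and $m^r\le m^s\lb\xi\rb^{-\delta}$ we get
\begin{equation}\label{bound}
\|u\|_{X^{T'}_{r,b}}\le CB,
\end{equation}
hence $\nu(T')\le C_1CB$. By continuity \eqref{bound} holds for all $T'\le T$ with $T'<T^*$. Now
\eqref{ap2} with $w=\lb\zeta\rb^3$ shows that $T^*>T$. Furthermore, for two such solutions and
every admissible $w\ne1$,
\begin{equation}\label{two}
\begin{split}
\sup_{0\le t\le T}\|u(t)\|_w&\le C(A,w)\|u_0\|_w,\\
\sup_{0\le t\le T}\|u(t)-\tilde u(t)\|_{L^2}&\le C(A,1)\|u_0-\tilde u_0\|_{L^2}.
\end{split}
\end{equation}
These solutions conserve the $L^2$-norm. By Duhamel's formula $\pd_x^{-1}u\in C([0,T],H^\infty)$,
and therefore
$$\frac12\frac d{dt}\D(u)^2=(i\omega(D)u,u^2)=\frac13\frac d{dt}\int u^3 .$$
So they conserve the energy as well.

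Now let $\mathcal K$ be a compact subset of the ball of radius $B$ in $\E^s$. Choose
$\lambda_0\ge1$ and $\lambda_{j+1}\ge16\lambda_j$ such that
$\int_{m\ge\lambda_j}m^{2s}|\widehat f|^2\le8^{-j}$ for all $f\in\mathcal K$ and $j\ge0$. Let
$\varpi=1$ on $[1,\lambda_0]$, $\varpi(\lambda_j)=2^j$, and let $\log\varpi$ be affine in
$\log\lambda$ in between. Then $w=m^s\varpi(m)$ is admissible, and $\|\cdot\|_w$ is bounded on
$\mathcal K$. Since $\varpi\to\infty$, a sequence which is bounded for $\|\cdot\|_w$ and converges in
$L^2$ also converges in $\E^s$, and the same is true uniformly in $t$.

For $u_0\in\mathcal K$ we truncate $\widehat{u_0}$ to $\{|\xi|\ge\frac1n,\ |\zeta|\le n\}$. By
\eqref{two} the corresponding solutions converge in $C([0,T],\E^s)$. The limit solves \eqref{KP},
and it inherits \eqref{bound} and \eqref{two}. This proves existence, (i), (iv) and the Lipschitz
bound. Taking for $\mathcal K$ a convergent sequence together with its limit, we obtain the
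continuity in (ii) from \eqref{two}.

Finally, the set $\{|\xi|+|V|\le K\}$ has measure $O(K^5)$. So Bernstein's inequality gives
$$\|f\|_{L^3}\ls\sum_{K\in2^\Z}K^{\frac56}\min\big(\|f\|_{L^2},K^{-1}\D(f)\big)
\ls\|f\|_{L^2}^{\frac16}\D(f)^{\frac56}.$$
This proves \eqref{GN} and the continuity of $E$ on $\E^1$. Hence (iii) passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
We may assume $u_0\ne0$. The function $X(t)=\|u_0\|_{L^2}\D(u(t))$ is continuous, and $X(0)<\Theta$.
By \eqref{GN} and the conservation laws,
$$\frac12X(t)^2-\frac{C_*}3X(t)^{\frac52}\le\|u_0\|^2_{L^2}E(u_0)<\frac{\Theta^2}{10}.$$
For $X(t)=\Theta$ the left hand side would equal $\frac1{10}\Theta^2$. Hence $X(t)<\Theta$ as long as
the solution exists, and $u$ stays bounded in $\E^1$. Theorem \ref{precise} can thus be iterated
with a fixed time step. By \eqref{duh} the resulting solution lies in the uniqueness class on each
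bounded time interval, and the statement on $H^k$ follows from (iv).
\end{proof}

\end{document}
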